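\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,enumerate,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{Theo}{\bf THEOREM}
\newtheorem{Prop}{\bf PROPOSITION}
\newtheorem*{Lem}{\bf LEMMA}
\newtheorem*{Cor}{\bf COROLLARY}
\newtheorem*{Def}{\bf DEFINITION}
\newtheorem{Ex}{\bf EXAMPLE}
\theoremstyle{remark}
\newtheorem*{Rem}{\bf Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}

\begin{document}

\title[Monotone equations of divergent type and their singular sets]
{\bfseries Monotone equations of divergent type and their singular sets.\\
The planar case.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The singular sets of Lipschitz solutions of the planar equations
$\dv G(\nabla u)=0$, with $G$ continuous and strictly monotone, are
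exactly the at most countable sets. A solution can therefore be nowhere
$C^1$, which answers the partial regularity question of Lamy and Tione.
We also determine which moduli of monotonicity force $C^1$ regularity:
the threshold is quartic.
\end{abstract}

\maketitle

\section*{Introduction}

Many second order equations in two variables can be replaced by two
differential forms on $T^*\R^2$. In Lychagin's theory (\cite{L}), a
solution becomes a surface on which the symplectic form $\Omega$ and a
second $2$-form $\omega$ both vanish. The equation is of divergent type
when $\omega$ can be taken closed. Banos (\cite{B}) observed that
$(\omega,\Omega)$ is then a Hitchin pair in the sense of Crainic
(\cite{Cr}), whether the equation is elliptic or not. He proposed to
handle it as one handles the Laplace equation, the conservation laws
$d\alpha=f\omega+g\Omega$ supplying the conjugate functions.

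We study a regularity problem for equations of divergent type. Consider the equation
\begin{equation}\label{eq}
\dv G(\nabla u)=0
\end{equation}
in a domain of the plane, where $G:\R^2\to\R^2$ is continuous and
\begin{equation}\label{mono}
(G(a)-G(b))\cdot(a-b)>0\qquad\text{for } a\neq b.
\end{equation}
Let $u$ be a Lipschitz solution, and let $\Sing(u)$ be the set of points
where it is not differentiable.

For uniformly elliptic equations, $u$ is $C^1$ by a theorem of Morrey
(\cite{M1}). De Silva and Savin (\cite{DS}) obtained the same conclusion
for two large classes of degenerate variational equations. Lacombe and
Lamy (\cite{LL}) extended it to all fields whose degeneracy set, where
ellipticity fails both from above and from below, is finite. They also
found a solution with one singular point. For a general field, the best
result we know of is due to Lamy and Tione (\cite{LT}): $\Sing(u)$ has
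zero length and $\nabla u$ is continuous on its complement. Using work of
Lacombe (\cite{La}), they proved moreover that $\Sing(u)$ is locally
finite if the graph of $G$ over the degeneracy set lies in finitely many
disjoint $C^1$ curves. Their main question, (Q) in \cite{LT}, was left
open: \emph{is $u$ always $C^1$ outside a closed set of measure zero?}

The answer is no, and one can say exactly what happens. We prove that
\begin{enumerate}[i)]
\item every at most countable subset of the disc, dense or not, is the
singular set of a Lipschitz solution of some equation
\eqref{eq}--\eqref{mono};
\item conversely, $\Sing(u)$ is always at most countable, and every
blow-up of $u$ is homogeneous of degree one;
\item a bound $(G(a)-G(b))\cdot(a-b)\geq\sigma(|a-b|)$ for $|a-b|\leq 1$,
with $\sigma$ positive and nondecreasing, forces all Lipschitz solutions
to be $C^1$ if and only if $\limsup_{t\to0}\sigma(t)/t^4=\infty$.
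\end{enumerate}
Nowhere $C^1$ solutions of elliptic \emph{systems} have been obtained by
convex integration (\cite{MS}). That method is not available here, since
\eqref{mono} makes the gradients of approximate solutions compact
(\cite{S}).

Some of our tools can be described in the language of \cite{B}, with pairs
of closed forms and conservation laws. Two pairs occur. The pair of \eqref{eq} gives a conjugate
function $v$, and $u+iv$ behaves like a holomorphic function. The pair of
the parabolic equation $\det D^2u=0$ governs the blow-ups, and one of its
conservation laws shows that their characteristics are straight.

The first part describes the pair of \eqref{eq} and proves i). We build
the solution first, by grafting cones on the function $z^2/2$, and we
recover the equation afterwards.

The second part is devoted to the blow-ups and contains the proofs of ii)
and iii).

\section{Monotone equations and Hitchin pairs}

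We identify $\R^2$ with $\C$ and write $a^\perp=ia$ and
$a\times b=\det(a,b)$. Open discs are denoted by $B_r(x)$, or $B_r$ if
$x=0$, and $\D$ is the unit disc. A real $2\times2$ matrix $X$ acts by
$X\xi=X^+\xi+X^-\bar\xi$ with $X^\pm\in\C$. Its determinant and operator
norm are
$$
\det X=|X^+|^2-|X^-|^2,\qquad |X|=|X^+|+|X^-|.
$$

\subsection{The conjugate function}

\begin{Def}
A monotone field is a continuous map $G:\R^2\to\R^2$ satisfying
\eqref{mono}. Its modulus on $\overline{B_L}$ is the positive function
$$
m_L(t)=\min\big\{(G(a)-G(b))\cdot(a-b):\ |a|,|b|\leq L,\ |a-b|\geq t\big\},
\qquad 0<t\leq 2L.
$$
A solution is a locally Lipschitz function satisfying \eqref{eq} in the
sense of distributions.
\end{Def}

Let $(x,p)$ be the coordinates of $T^*\R^2$. When $G$ is smooth, the
Hitchin pair of \eqref{eq} is
$$
\omega=dG_1(p)\wedge dx_2-dG_2(p)\wedge dx_1,\qquad
\Omega=dx_1\wedge dp_1+dx_2\wedge dp_2 .
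$$
The forms $-\Omega$ and $\omega$ have the primitives $p\cdot dx$ and
$G(p)^\perp\cdot dx$. These two conservation laws still make sense when
$G$ is only continuous. On the graph of $du$ over a disc, they integrate
to $u$ and to the \emph{conjugate function} $v$, defined up to a constant
by $\nabla v=G(\nabla u)^\perp$. We always write $w=(u,v)=u+iv$.

Let $X_a$ be the matrix with rows $a$ and $G(a)^\perp$, and let
$K_G=\{X_a,\ a\in\R^2\}$. On a disc, $u$ is a solution if and only if it
is the first component of a locally Lipschitz map $w$ with $Dw\in K_G$
almost everywhere. Moreover
\begin{equation}\label{det}
\det(X_a-X_b)=(G(a)-G(b))\cdot(a-b).
\end{equation}
This dictionary is classical in the language of Beltrami equations and
differential inclusions (see \cite[Chapter 16]{AIM}, \cite{S} and
\cite{LT}). For any map $w$ and two points $x,y$, we set
$$
\delta w=Dw(x)-Dw(y).
$$

\begin{Ex}[Laplace equation]\label{laplace}
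If $G(p)=p$, the map $w$ is holomorphic. For $w=z^2/2$ we have
$|\delta w|=|x-y|$ and $\det\delta w=|x-y|^2$.
\end{Ex}

Composing $w$ with an invertible linear map amounts to choosing another
basis of the pencil spanned by $\omega$ and $\Omega$. With this freedom,
the example above is the only non-degenerate quadratic one.

\begin{Lem}
Let $Q:\R^2\to\R^2$ be a homogeneous quadratic map with $\det DQ(\xi)>0$
for $\xi\neq0$. There are real linear maps $M,N$ with $\det M\det N>0$
such that $Q(x)=M\big((Nx)^2/2\big)$.
\end{Lem}

\begin{proof}
A nontrivial combination of the components $Q_1,Q_2$ has no critical
point except $0$, so it is a non-degenerate quadratic form. It can be
joined to its opposite through such combinations, hence it is indefinite.
Choose linear coordinates in which $Q_2=x_1x_2$. For a suitable $b$ we
have $Q_1-bQ_2=\alpha x_1^2-\beta x_2^2$, and $\alpha\beta>0$. After
rescaling the coordinates, $Q_1$ and $Q_2$ span the same plane as
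$x_1^2-x_2^2$ and $x_1x_2$. This gives $M$ and $N$. The sign follows from
$\det DQ(\xi)=\det M\det N\,|N\xi|^2$.
\end{proof}

\begin{Ex}[A conical point]\label{cone}
For $\varepsilon>0$, put
$$
\mathcal C(z)=\frac{2z^2}{3|z|},\qquad
W_\varepsilon(z)=\frac{z^2}{2}+\varepsilon\,\mathcal C(z).
$$
With $n=z/|z|$, one finds $\partial_zW_\varepsilon=z+\varepsilon n$ and
$\partial_{\bar z}W_\varepsilon=-\varepsilon n^3/3$. Let $x,y\neq 0$ have
directions $n,n'$, and let $d=|n-n'|\leq2$. Then
$|n^3-n'^3|=d\,|3-d^2|$ and $(x-y)\cdot(n-n')\geq0$. Since
$d^2-d^2(3-d^2)^2/9=d^4(6-d^2)/9$, we obtain
\begin{equation}\label{model}
\det\delta W_\varepsilon\geq|x-y|^2+\tfrac29\varepsilon^2d^4,\qquad
|\delta W_\varepsilon|\leq|x-y|+2\varepsilon d .
\end{equation}
\end{Ex}

\begin{Rem}
Up to linear changes, $\mathcal C$ is the cone behind the singular
solution of \cite{LL}. The curve described by $D\mathcal C$ and its
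quartic inequality go back to work of Lorent and Peng on the eikonal
equation (\cite{LP}). What matters for us is that $\mathcal C$ can be
added to $z^2/2$ with no loss in \eqref{model}.
\end{Rem}

\subsection{Grafting a cone}

\begin{Def}
Let $F\subset\D$ be finite and let $c>0$. A Lipschitz map $w:\D\to\R^2$
is $(F,c)$-admissible if it is smooth on $\D\setminus F$ and
\begin{equation}\label{adm}
\det\delta w\geq c\max\big(|x-y|^2,\,|\delta w|^4\big)
\qquad\text{for all }x,y\in\D\setminus F .
\end{equation}
\end{Def}

By example \ref{laplace}, the map $z^2/2$ is $(\emptyset,1/4)$-admissible.

\begin{Prop}\label{graft}
Let $w$ be $(F,c)$-admissible, $x_0\in\D\setminus F$, $0<c'<c$ and
$\eta>0$. There is an $(F\cup\{x_0\},c')$-admissible map
$\tilde w=(\tilde u,\tilde v)$ with $\|\tilde w-w\|_{W^{1,\infty}}\leq\eta$
such that, for some unit vector $e$, the following limit exists and is
not zero:
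\begin{equation}\label{theta}
\theta=\lim_{t\to0^+}
\frac{\tilde u(x_0+te)+\tilde u(x_0-te)-2\tilde u(x_0)}{t}.
\end{equation}
\end{Prop}

\begin{proof}
Move the origin to $x_0$. Let $P$ be the Taylor polynomial of degree two
of $w$ at $0$, and $Q$ its quadratic part. Applying \eqref{adm} to the
points $t\xi$ and $0$ and letting $t\to0$, we get
$\det DQ(\xi)\geq c|\xi|^2$. The lemma provides $M$ and $N$, and
\begin{equation}\label{MN}
\det M\det N\,|N\xi|^2\geq c|\xi|^2 .
\end{equation}
Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. For small
$\rho>0$, define
$$
\tilde w=w+\psi,\qquad
\psi(x)=\chi(x/\rho)\big(P(x)-w(x)+\rho^2M\mathcal C(Nx)\big).
$$
The constants in the symbols $O$ below do not depend on $\rho$, $x$ or
$y$. We have $\|\psi\|_{W^{1,\infty}}=O(\rho^2)$. On $B_{\rho/2}$, the map
$\tilde w$ is the sum of an affine map and of
$M\circ W_{\rho^2}\circ N$. The first component of
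$M\circ\mathcal C\circ N$ is even, homogeneous of degree one and not
identically zero, which gives \eqref{theta}.

It remains to check \eqref{adm} with the constant $c'$. Nothing has
changed if $x$ and $y$ are both outside $B_\rho$.

Suppose that both are in $B_{\rho/2}$, and let $d$ be the distance between
the directions of $Nx$ and $Ny$. By \eqref{model} and \eqref{MN},
$$
\det\delta\tilde w\geq c|x-y|^2+\tfrac29\det M\det N\,\rho^4d^4,
$$
and therefore
$$
|\delta\tilde w|^4=O\big(|x-y|^4+\rho^8d^4\big)=O(\rho^2)\det\delta\tilde w .
$$
This is enough when $\rho$ is small.

In the remaining case we may assume $|x|<\rho$ and $|y|\geq\rho/2$. Since
$Dw$ is bounded, and is Lipschitz on a fixed disc around $0$,
\begin{equation}\label{compar}
c|x-y|^2\leq\det\delta w\leq|\delta w|^2=O(|x-y|^2).
\end{equation}
We claim that $|\delta\psi|=O(\rho)|x-y|$. If $|x-y|\leq\rho/4$, the
segment $[x,y]$ avoids $B_{\rho/4}$, and $D^2\psi=O(\rho)$ outside this
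disc. If $|x-y|>\rho/4$, we use $D\psi=O(\rho^2)$. The claim and
\eqref{compar} give
$$
\det\delta\tilde w=(1+O(\rho))\det\delta w,\qquad
|\delta\tilde w|=(1+O(\rho))|\delta w|,
$$
and we conclude by taking $\rho$ small.
\end{proof}

\subsection{Solutions with a prescribed singular set}

To recover the equation from the map we need an extension result. The
theorem of Kirszbraun and Valentine (\cite{V}) states that a $1$-Lipschitz
map from a subset of a Hilbert space to $\R^2$ has a $1$-Lipschitz
extension to the whole space. Combining it with an embedding of Schoenberg
type (\cite{Sc}) is a classical way to preserve other moduli of continuity.

\begin{Prop}\label{ext}
Let $\mathcal K$ be a nonempty set of matrices such that
$\det(X-Y)\geq\frac18|X-Y|^4$ for $X,Y\in\mathcal K$. There is a monotone
field $G$ with $\mathcal K\subset K_G$ and, for an absolute constant
$c_0>0$,
$$
(G(a)-G(b))\cdot(a-b)\geq c_0\min\big(|a-b|^4,|a-b|^2\big).
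$$
\end{Prop}

\begin{proof}
Let $X,Y\in\mathcal K$ and $t=|X^+-Y^+|^2$. We have
$$
|X^--Y^-|^2\leq t-t^2/8\leq 4(1-e^{-t/4})=\|\Phi(X^+)-\Phi(Y^+)\|^2,
$$
where $\Phi(\zeta)\in L^2(\R^2)$ is the function
$\sqrt{2/\pi}\,\exp(-|\cdot-\zeta|^2/2)$. Thus $\Phi(X^+)\mapsto X^-$ is
well defined and $1$-Lipschitz. Extending it and composing with $\Phi$, we
obtain $h:\C\to\C$ such that $X^-=h(X^+)$ on $\mathcal K$ and
$$
|h(\zeta)-h(\zeta')|^2\leq4\big(1-e^{-|\zeta-\zeta'|^2/4}\big).
$$
In particular $h$ is bounded. Let $K=\{X:\ X^-=h(X^+)\}$. For $X,Y\in K$
and $t$ as above, $|X-Y|\leq2\sqrt t$, so that
\begin{equation}\label{K}
\det(X-Y)\geq t-4(1-e^{-t/4})\geq c_0\min\big(|X-Y|^4,|X-Y|^2\big).
\end{equation}
The first row of the element of $K$ with $X^+=\zeta$ is
$\bar\zeta+h(\zeta)$. This function of $\zeta$ is continuous, injective by
\eqref{K}, and proper. By invariance of domain it is a homeomorphism of the
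plane. Hence $K=K_G$ for a continuous $G$, and \eqref{det} and \eqref{K}
give the inequality.
\end{proof}

\begin{Theo}[Realization]
Let $S\subset\D$ be at most countable. There are a monotone field $G$
satisfying
$$
(G(a)-G(b))\cdot(a-b)\geq\min\big(|a-b|^4,|a-b|^2\big)
\qquad\text{for all }a,b\in\R^2
$$
and a Lipschitz solution $u$ of \eqref{eq} on $\D$ such that $\Sing(u)=S$.
If $S$ is dense, $u$ is not $C^1$ on any nonempty open set.
\end{Theo}

\begin{proof}
List the points of $S$ without repetition as $z_1,z_2,\dots$, and choose
numbers $1/4>c_1>c_2>\dots>1/8$. Start from $w_0=z^2/2$. Proposition
\ref{graft} gives successively $(\{z_1,\dots,z_k\},c_k)$-admissible maps
$w_k$, with limits $\theta_k\neq0$ in \eqref{theta} at $z_k$, such that
$$
\|w_k-w_{k-1}\|_{W^{1,\infty}}\leq
2^{-k-1}\min\big(1,|\theta_1|,\dots,|\theta_{k-1}|\big).
$$
Let $w=(u,v)$ be their limit, or the last of them if $S$ is finite. The
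Lipschitz constant of $w-w_k$ is at most $2^{-k-1}\min(1,|\theta_k|)$.

At $z_k$, the quotient in \eqref{theta} formed with $u$ has therefore
modulus at least $|\theta_k|/4$ for small $t$. So $z_k\in\Sing(u)$. At a
point $x\notin S$ every $w_k$ is differentiable, and the Lipschitz constant
of $w-w_k$ tends to $0$. So $w$ is differentiable at $x$, with
$Dw(x)=\lim Dw_k(x)$. Hence $\Sing(u)=S$.

Passing to the limit in \eqref{adm}, we see that proposition \ref{ext}
applies to $\mathcal K=Dw(\D\setminus S)$. It gives a field $G$ with
$Dw\in K_G$ almost everywhere. Then $u$ solves \eqref{eq} for $G$, and also
for $G/c_0$.
\end{proof}

\begin{Rem}
The closure of $\mathcal K$ is a compact set on which
$\det(X-Y)\geq|X-Y|^4/8$. By \cite{S} it is elliptic in the sense of
\cite{LT}, so question (Q:DI) of \cite{LT}, on partial regularity for
elliptic differential inclusions, has a negative answer too. The field
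$(p',p'')\mapsto(G(p'),p'')$ on $\R^2\times\R^{n-2}$ gives nowhere $C^1$
solutions in every dimension $n\geq2$. We do not claim that these fields
are gradients.
\end{Rem}

\section{Conservation laws and blow-ups}

We now fix a monotone field $G$. A \emph{blow-up} of a solution $u$ at $x_0$
is a locally uniform limit of $(u(x_0+r_kx)-u(x_0))/r_k$ with $r_k\to0^+$.
Homogeneous will mean positively homogeneous of degree one.

\subsection{Analytic approximations}

This subsection collects the tools we need, in a form suited to sequences.
The approximation is of a standard type (compare \cite{LL}). The stability
of the gradient at points of differentiability, and the idea that the
measure $|\det D^2u|$ of a blow-up concentrates at the origin, are due to
Lamy and Tione (\cite{LT}). We give complete proofs.

Call a field \emph{regular} if it is real-analytic on $\R^2$ and the
symmetric part of its differential is everywhere positive definite. For such
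fields, $w$ obeys an argument principle.

\begin{Prop}\label{degree}
Let $u$ be an analytic solution, for a regular field, near
$\overline{B_r(x_0)}$. If the map
$$
W(x)=w(x)-w(x_0)-Dw(x_0)(x-x_0)
$$
does not vanish on $\partial B_r(x_0)$, its winding number along this circle
is at least $2$.
\end{Prop}

\begin{proof}
Take $x_0=0$ and write $W=(U,V)$. The function $U$ is not identically zero,
since otherwise $V$ would be. Let $U_k$ be its first nonzero Taylor term,
of degree $k\geq2$. Write the differential of the field at $\nabla u(0)$ as
$\xi\mapsto A\xi+\beta\xi^\perp$, with $A$ symmetric and positive definite.
Then $V=V_k+O(|x|^{k+1})$, where $V_k$ is a form of degree $k$ and
$$
\nabla(V_k+\beta U_k)=(A\nabla U_k)^\perp .
$$
So $U_k+i(V_k+\beta U_k)/\sqrt{\det A}$ is holomorphic in the variable
$z=A^{-1/2}x$, and it is a nonzero multiple of $z^k$. Hence $0$ is an
isolated zero of $W$, of index $k$. By \eqref{det}, $\det DW\geq0$
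everywhere, so the rest of the disc contributes a nonnegative degree.
\end{proof}

\begin{Def}
An approximating sequence for $G$ on an open set $U$, with limit $u$, is a
sequence of analytic functions $u_n$ such that
\begin{enumerate}[i)]
\item each compact subset of $U$ lies in the domain of $u_n$ for large $n$,
and $u_n\to u$ locally uniformly on $U$;
\item the gradients $\nabla u_n$ are uniformly bounded;
\item $\dv G_n(\nabla u_n)=0$, where the fields $G_n$ are regular and converge
to $G$ locally uniformly.
\end{enumerate}
We attach to it the measures $\mu_n=|\det D^2u_n|\,dx$.
\end{Def}

\begin{Prop}\label{approx}
Let $u$ be a solution near a closed disc $\overline B$, with $|\nabla u|\leq L$.
After replacing $G$ by a monotone field which agrees with it on
$\overline{B_L}$, the function $u$ is the limit of an approximating sequence on
any smaller concentric disc.
\end{Prop}

\begin{proof}
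Let $\pi$ be the nearest point projection on $\overline{B_L}$, and let
$\chi\geq0$ be a smooth function with compact support, equal to $1$ on $B_{3L}$.
Replace $G$ by
$$
\chi(p)G(p)+\Lambda(p-\pi(p)),\qquad \Lambda\geq1 .
$$
This field is strictly monotone on $B_{3L}$. If $\Lambda$ is large, it is also
strictly monotone near each point with $|p|>2L$. Indeed
$D(p-\pi(p))\geq\frac12$ there, while
$((\chi G)(a)-(\chi G)(b))\cdot(a-b)\geq-C|a-b|^2$ for $|a-b|\leq1$. Restricting
to lines, we see that it satisfies \eqref{mono}. It has the form
$\Lambda p+H(p)$, with $H$ bounded and uniformly continuous.

Let $H_n$ be the convolution of $H$ with a Gaussian of variance $1/n$, and let
$G_n(p)=(\Lambda+\frac1n)p+H_n(p)$. This field is regular and Lipschitz, and
$DG_n\xi\cdot\xi\geq|\xi|^2/n$. By the classical theory of uniformly elliptic
equations, it has a unique weak solution $u_n\in u+H^1_0(B)$, which is analytic
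in $B$ (see \cite{M2} for the regularity). Testing both equations with $u_n-u$
gives
\begin{equation}\label{test}
\int_B\big(G_n(\nabla u_n)-G_n(\nabla u)\big)\cdot\nabla(u_n-u)
=\int_B(G-G_n)(\nabla u)\cdot\nabla(u_n-u).
\end{equation}
Since the $H_n$ are uniformly bounded, $u_n$ is bounded in $H^1(B)$. Both sides
of \eqref{test} then tend to $0$.

We have $(\Lambda+\frac1n)\Delta u_n=-\dv H_n(\nabla u_n)$. By the
Calder\'on--Zygmund estimates, $\nabla u_n$ is bounded in $L^4_{\rm loc}(B)$, and
so is $Dw_n$. The oscillation of $w_n$ on each compact set is thus bounded. If
$\overline{B_r(x_0)}\subset B$, the least singular value of $Dw_n(x_0)$ is at most
$$
r^{-1}\max_{\partial B_r(x_0)}|w_n-w_n(x_0)|,
$$
for otherwise the winding number in proposition \ref{degree} would be $\pm1$. But
this singular value is at least $|\nabla u_n(x_0)|-\sup|H|$. So $\nabla u_n$ is
locally uniformly bounded.

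The integrand on the left of \eqref{test} is nonnegative. By \eqref{mono},
$\nabla u_n\to\nabla u$ locally in measure, hence in $L^1(B)$. It follows that
$u_n\to u$ in $W^{1,1}(B)$ and locally uniformly.
\end{proof}

\begin{Prop}\label{basic}
Let $(u_n)$ be an approximating sequence on $U$, with limit $u$.
\begin{enumerate}[i)]
\item $u$ is a solution. The conjugate functions, normalized at a point, converge
uniformly on closed discs of $U$.
\item If $u$ is differentiable at $x_0$ and $x_n\to x_0$, then
$\nabla u_n(x_n)\to\nabla u(x_0)$. Moreover $\nabla u$ is continuous on
$U\setminus\Sing(u)$.
\item The measures $\mu_n$ are uniformly bounded on each compact subset of $U$.
\end{enumerate}
\end{Prop}

\begin{proof}
For a test function $\eta\geq0$,
\begin{multline*}
\int\eta\,\big(G_n(\nabla u_n)-G(\nabla u)\big)\cdot\nabla(u_n-u)\\
=-\int(u_n-u)\,G_n(\nabla u_n)\cdot\nabla\eta-\int\eta\,G(\nabla u)\cdot\nabla(u_n-u)
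\longrightarrow0 .
\end{multline*}
By \eqref{mono}, $\nabla u_n\to\nabla u$ locally in measure. Hence
$G_n(\nabla u_n)\to G(\nabla u)$ in $L^1_{\rm loc}$, and i) follows.

For ii), let $a=\nabla u(x_0)$. If $r_n\to0$ slowly enough, the functions
$(u_n(x_n+r_nx)-u_n(x_n))/r_n$ form an approximating sequence on $\R^2$ with limit
$a\cdot x$. Suppose that $\nabla u_n(x_n)\to b\neq a$ along a subsequence. By i), the
maps $W$ attached to these functions at the origin converge uniformly on
$\overline{B_1}$ to the linear map $X_a-X_b$. Its winding number is $1$ by
\eqref{det}, and this contradicts proposition \ref{degree}. If now $y_k\to x_0$
outside $\Sing(u)$, we can choose increasing $n_k$ with
$|\nabla u_{n_k}(y_k)-\nabla u(y_k)|\leq1/k$. Then $\nabla u(y_k)\to a$.

Finally, $\operatorname{tr}\big(DG_n(\nabla u_n)D^2u_n\big)=0$ implies
$\det D^2u_n\leq0$. Two integrations by parts give
$$
\int\eta\,d\mu_n=\frac12\int D^2\eta\big(\nabla u_n^\perp,\nabla u_n^\perp\big),
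$$
which proves iii).
\end{proof}

\subsection{A conservation law of the equation $\det D^2u=0$}

The equation of developable graphs corresponds to the Hitchin pair
$(dp_1\wedge dp_2,\Omega)$. The $1$-form $\alpha=p_1(x_1dp_1+x_2dp_2)$ satisfies
\begin{equation}\label{law}
d\alpha=x_2\,dp_1\wedge dp_2+p_1\,\Omega .
\end{equation}
In the terminology of \cite{B}, it is a conservation law with generating function
$x_2$ and conjugate function $p_1$. We use it to obtain a stable version of the fact
that developable surfaces are ruled. For exact solutions, that fact is due to Hartman
and Nirenberg in class $C^2$ (\cite{HN}); see Korobkov (\cite{K}) for class $C^1$. Our
limits are only known to be Lipschitz.

\begin{Lem}
Let $\Gamma$ be a compact embedded analytic arc, $\widehat\Gamma$ its convex hull and
$d$ its diameter. Let $f$ be smooth near $\widehat\Gamma$, and let $\ell$ be the affine
function tangent to $f$ at some point of $\Gamma$. Then
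$$
\sup_{\widehat\Gamma}|f-\ell|\leq5d\sqrt{\tau^2+\mu},\qquad\text{where}\quad
\tau=\int_\Gamma|d\nabla f|,\quad\mu=\int_{\widehat\Gamma}|\det D^2f| .
$$
\end{Lem}

\begin{proof}
We may assume $\ell=0$, so that $p=\nabla f$ satisfies $|p|\leq\tau$ on $\Gamma$. Let
$y\neq z$ be points of $\Gamma$. Choose Euclidean coordinates with $y=0$ and $z$ on the
$x_1$-axis. We claim that
\begin{equation}\label{chord}
\frac12\int_{[y,z]}p_1^2\leq d\,(3\tau^2+\mu).
\end{equation}

This is clear if $\Gamma$ lies in the axis. Otherwise, the axis cuts the part of $\Gamma$
between $y$ and $z$ into finitely many arches. Each arch lies on one side of the axis and
meets it only at the two ends of an interval, its base. The bases cover $[y,z]$. Two arches
on the same side do not cross, so their bases are nested or have disjoint interiors. On each
side, keep the arches with maximal base. Their bases still cover $[y,z]$, and the Jordan
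domains bounded by these arches and their bases are disjoint subsets of $\widehat\Gamma$.

Let $\gamma$ be such an arch, $[a,b]$ its base and $D$ its domain. Pull $\alpha$ back by
$df$. By \eqref{law}, $d\alpha=x_2\det D^2f\,dx_1\wedge dx_2$. On the base,
$$
\int_a^b\alpha=\Big[\frac{x_1p_1^2}{2}\Big]_a^b-\frac12\int_a^bp_1^2\,dx_1 .
$$
Since $|x|\leq d$ on $\widehat\Gamma$, we have
$$
\Big|\int_\gamma\alpha\Big|\leq d\,\tau\int_\gamma|dp|,\qquad
\Big|\Big[\frac{x_1p_1^2}{2}\Big]_a^b\Big|\leq\frac{b-a}{2}\,\tau^2+d\,\tau\int_\gamma|dp| .
$$
Stokes' formula now gives
$$
\frac12\int_a^bp_1^2\,dx_1\leq\frac{b-a}{2}\,\tau^2+2d\,\tau\int_\gamma|dp|
+d\int_D|\det D^2f| .
$$
On each side the bases have total length at most $d$. Summing, we get \eqref{chord}.

By the Cauchy--Schwarz inequality, the oscillation of $f$ on any chord of $\Gamma$ is at most
$d\sqrt{6\tau^2+2\mu}$. As $f$ vanishes at a point of $\Gamma$, $|f|$ is at most twice this
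number on every chord. Finally, the chords cover $\widehat\Gamma$. Indeed, if $x$ lies on no
chord, the directions from $x$ to $\Gamma$ form a compact connected subset of the circle with no
antipodal pair. This is an arc shorter than $\pi$, so $x\notin\widehat\Gamma$.
\end{proof}

\begin{Prop}\label{three}
Let $(u_n)$ be an approximating sequence on $\R^2$ with limit $u$ and $u_n(0)=0$. Assume that
$\mu_n\to0$ on compact subsets of $\R^2\setminus\{0\}$. Then the function
$$
\phi=x\cdot\nabla u-u
$$
takes at most three values on $\R^2\setminus\Sing(u)$, and $u$ is homogeneous near the origin.
\end{Prop}

\begin{proof}
Let $L$ bound the gradients and put $\phi_n=x\cdot\nabla u_n-u_n$. Both $|\phi_n|$ and $|\phi|$
are at most $2L|x|$. So if $\phi$ takes finitely many values, it vanishes almost everywhere near
$0$, and the second assertion follows from the first.

\smallskip\noindent\emph{Good levels.}
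With $p=\nabla u_n$ we have $d\phi_n=x\cdot dp$, hence
$$
d\phi_n\wedge dp_1=-x_2\,dp_1\wedge dp_2,\qquad d\phi_n\wedge dp_2=x_1\,dp_1\wedge dp_2 .
$$
Let $\tau_n(c,R)$ be the integral of $|d\nabla u_n|$ over $\{\phi_n=c\}\cap B_R$. By the coarea
formula, proposition \ref{basic} iii) and the hypothesis,
$$
\int_\R\tau_n(c,R)\,dc=\int_{B_R}|x|\,d\mu_n\longrightarrow0 .
$$
After extracting a subsequence, almost every $c\neq0$ has the following properties, and we then
call it good:
\begin{enumerate}[a)]
\item $\tau_n(c,R)\to0$ for every integer $R$;
\item $c$ is a regular value of the $\phi_n$ and of their restrictions to the circles
$\partial B_R$, $R$ an integer;
\item $u$ does not coincide on a nonempty open set with a function $a\cdot x-c$.
\end{enumerate}
Indeed b) follows from Sard's theorem, and c) excludes countably many values.

Differentiating the solutions $u_n(tx)/t$ at $t=1$, we get
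$\dv(DG_n(\nabla u_n)\nabla\phi_n)=0$. So $\phi_n$ satisfies the maximum principle, and a good
level has no closed component in $\overline{B_R}$. It consists of finitely many disjoint analytic
arcs with ends on $\partial B_R$.

\smallskip\noindent\emph{Good levels become straight.}
Let $y,y'\notin\Sing(u)$ and let $c$ be good, with $\phi(y)<c<\phi(y')$. By proposition
\ref{basic} ii), there is $\rho>0$ such that $\phi_n<c$ on $B_\rho(y)$ and $\phi_n>c$ on
$B_\rho(y')$ for large $n$. Take an integer $R$ such that $B_R$ contains both discs. A generic path
from $y$ to $y'$ crosses the level an odd number of times. So one of its arcs, say $\Gamma_n$,
separates the two discs in $\overline{B_R}$. It avoids $B_{2r}$, where $r=|c|/(4L)$.

Let $\gamma_n\subset\Gamma_n$ be subarcs whose convex hulls avoid $B_r$, and let $\gamma$ be the
Hausdorff limit of a subsequence. The affine functions tangent to $u_n$ along $\Gamma_n$ have the form
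$a_n\cdot x-c$. We have $\tau_n(c,R)\to0$ and $\mu_n(\overline{B_R}\setminus B_r)\to0$, so the lemma
shows that $u=a\cdot x-c$ on the convex hull of $\gamma$, for some $a$. By c), this hull has empty
interior. As $\gamma$ is connected, it is a segment or a point, and $u$ is affine on it.

It follows that the hull of the whole arc $\Gamma_n$ avoids $B_r$ for large $n$. Otherwise, for
infinitely many $n$, some initial subarc $\gamma_n$ would have its hull at distance exactly $r$ from
$0$. A limit $\gamma$, being its own hull, would be at distance $r$ from $0$. But it avoids $B_{2r}$.

Thus a subsequence of $\Gamma_n$ converges to a segment on which $u$ is affine. This segment avoids
$B_\rho(y)$ and $B_\rho(y')$, and it meets every path joining them in $\overline{B_R}$. It is therefore
a full chord of $B_R$ which separates the two discs.

Two chords obtained along the same subsequence from different levels cannot cross transversally inside
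$B_R$. To see this, take a small parallelogram centred at the crossing point, with sides parallel to the
chords. For large $n$, one arc would join two opposite sides within the parallelogram, and the other arc
would join the other two sides. The two levels of $\phi_n$ would then meet.

\smallskip\noindent\emph{Conclusion.}
Assume that $\phi$ takes four different values at $y_1,\dots,y_4$. Choose six different good levels, one
strictly between each pair of values. Apply the above to each pair, and let $R\to\infty$ along a
subsequence. We get lines $\Lambda_{ij}$, on which $u$ is affine, such that $\Lambda_{ij}$ strictly
separates $y_i$ from $y_j$. No two of them cross, so we may assume that they are all vertical. The $y_i$
then have different abscissae, and we number them from left to right. The open strip $\Sigma$ between
$\Lambda_{12}$ and $\Lambda_{34}$ contains $y_2$ and $y_3$.

Since $u$ is Lipschitz, its slopes along these two lines are equal. So $u$ agrees on $\partial\Sigma$ with
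an affine function $\ell$. Put
$$
E=\big(G(\nabla u)-G(\nabla\ell)\big)\cdot\nabla(u-\ell)\geq0,\qquad
\Sigma_k=\Sigma\cap\{k<|x_2|<k+1\}.
$$
Test the equation with the product of $(u-\ell)\mathbf 1_\Sigma$ by a cutoff function of $x_2$. With the
Poincar\'e inequality across the strip, this gives
$$
\int_{\Sigma\cap\{|x_2|<k\}}E\leq C\int_{\Sigma_k}|u-\ell|\leq C'\int_{\Sigma_k}|\nabla(u-\ell)| .
$$
The right side is bounded, so $E\in L^1(\Sigma)$ and $\int_{\Sigma_k}E\to0$. By \eqref{mono}, the right side
then tends to $0$. Hence $E=0$ and $u=\ell$ on $\Sigma$. This gives $\phi(y_2)=\phi(y_3)$, a contradiction.
\end{proof}

\subsection{Conical solutions and the singular set}

The next proposition shows that the exponent $4$ in example \ref{cone} cannot be improved by any choice of
cone.

\begin{Prop}\label{cones}
Let $u$ be a homogeneous solution on $\R^2$ with $|\nabla u|\leq L$.
\begin{enumerate}[i)]
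\item $u$ is $C^1$ on $\R^2\setminus\{0\}$.
\item If $u$ is not linear, there is a constant $C$ such that $m_L(t)\leq Ct^4$ for all small $t$.
\end{enumerate}
\end{Prop}

\begin{proof}
Normalize $v(0)=0$. Then $w$ is homogeneous, and $w=x_2\gamma(x_1/x_2)$ for $x_2>0$, where
$\gamma(s)=w(s,1)$. Let $Z=\gamma'$. The matrix $X(s)=Dw(s,1)$ has columns $Z$ and $\gamma-sZ$, and its first
row is $p(s)=\nabla u(s,1)$. For $a<b$ in a set of full measure, the columns of $X(b)-X(a)$ are
\begin{equation}\label{col}
Z(b)-Z(a)\qquad\text{and}\qquad\int_a^b\big(Z-Z(a)\big)\,ds-b\big(Z(b)-Z(a)\big).
\end{equation}
By \eqref{det},
\begin{equation}\label{skew}
\big(G(p(b))-G(p(a))\big)\cdot\big(p(b)-p(a)\big)=\big(Z(b)-Z(a)\big)\times\int_a^b\big(Z-Z(a)\big)\,ds .
\end{equation}
The right side is $O(b-a)$. So $p$ is uniformly continuous on a set of full measure, and $w$ is $C^1$ for
$x_2>0$. In particular \eqref{col} and \eqref{skew} hold for all $a<b$. Rotating the coordinates, we obtain i).

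Suppose that $u$ is not linear. Rotations and the change $(u,G(p))\mapsto(-u,-G(-p))$ preserve $m_L$. We may
therefore assume that $f(s)=u(s,1)$ goes strictly below its chord somewhere on a compact interval $I$. There is
then a compact interval $J$ of positive length such that, for $\xi\in J$, the minimum
$$
k(\xi)=\min_{s\in I}\big(f(s)-\xi s\big)
$$
is attained only in the interior of $I$. Let $A$ be the compact set of all these minimum points, for $\xi\in J$.
At a minimum point associated with $\xi$,
$$
p(s)=(\xi,k(\xi)),\qquad Z(s)=(\xi,y(\xi)),\qquad\text{where } y(\xi)=-G_2(\xi,k(\xi)).
$$
The function $y$ is continuous, and $p_1:A\to J$ is nondecreasing and onto.

Let $(a,b)$ be a bounded component of $\R\setminus A$. Then $p_1(a)=p_1(b)$, hence $p(a)=p(b)$ and $X(a)=X(b)$. By
\eqref{col}, the mean of $Z$ on $(a,b)$ is $Z(a)$. So, in an integral of $Z$ between two points of $A$, we may
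replace $Z$ on each such gap by its value at the ends.

Extend $p_1|_A$ to the convex hull of $A$ by making it constant on each gap, and let $\nu$ be the image of the
Lebesgue measure under this extension. It is a finite measure on $J$. Let $[\xi,\xi+t]\subset J$, and let $\lambda$
be the affine function which agrees with $y$ at $\xi$ and $\xi+t$. Formula \eqref{skew}, applied to two points of $A$
where $p_1$ takes these values, gives
\begin{equation}\label{conc}
0<m_L(t)\leq t\int_{(\xi,\xi+t)}(y-\lambda)\,d\nu .
\end{equation}

A continuous function which is not concave lies strictly below its chord on the interior of some interval. So
\eqref{conc} shows that $y$ is concave. Shrinking $J$, we may assume that the positive measure $\nu'=-y''$ is finite
on $J$. On $(\xi,\xi+t)$ we have $y-\lambda\leq t\,\nu'((\xi,\xi+t))$, and therefore
$$
m_L(t)\leq t^2\,\nu\big((\xi,\xi+t)\big)\,\nu'\big((\xi,\xi+t)\big).
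$$
For small $t$, the interval $J$ contains at least $|J|/(2t)$ disjoint open intervals of length $t$. On one of them,
$\nu+\nu'$ has mass at most $2t\,(\nu+\nu')(J)/|J|$. This proves ii).
\end{proof}

We measure the size of a singularity by
$$
\osc(x)=\lim_{r\to0}\ \diam\nabla u\big(B_r(x)\setminus\Sing(u)\big).
$$

\begin{Theo}[Structure]
Let $G$ be a monotone field and let $u$ be a solution on an open subset of $\R^2$.
\begin{enumerate}[i)]
\item $\Sing(u)=\{\osc>0\}$, and the set $\{\osc\geq\varepsilon\}$ is locally finite for every $\varepsilon>0$. In
particular $\Sing(u)$ is at most countable.
\item Every blow-up of $u$ at a point $x_0$ is a homogeneous solution, of class $C^1$ away from the origin. It is
linear if and only if $x_0\notin\Sing(u)$.
\end{enumerate}
\end{Theo}

\begin{proof}
The statement is local. By proposition \ref{approx}, we may assume that $u$ is the limit of an approximating sequence
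on a disc $U$; the change of $G$ does not affect the values taken by the gradients of $u$ and of its blow-ups. By
proposition \ref{basic} iii), we may also assume that $\mu_n$ converges weakly to a Radon measure $\mu$ on $U$.

If $\osc(x)=0$, then $u$ differs from a fixed linear function by a function with arbitrarily small Lipschitz constant
near $x$. So $x\notin\Sing(u)$. The converse follows from proposition \ref{basic} ii).

We will use the following construction twice. Let $x_k$ stay in a compact subset of $U$, let $r_k\to0$, and let
$A_k\subset U$ be compact sets with $\mu(A_k)\to0$. After extraction, $(u(x_k+r_kx)-u(x_k))/r_k$ converges to a function
$u^\infty$. Choose increasing integers $n(k)$ so large that
\begin{enumerate}[a)]
\item $|u_{n(k)}-u|\leq r_k/k$ on $B_{\sqrt{r_k}}(x_k)$;
\item $\mu_{n(k)}(A_k)\leq\mu(A_k)+1/k$;
\item $\diam\nabla u_{n(k)}\big(B_{r_k/k}(x_k)\big)\geq\osc(x_k)/2$.
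\end{enumerate}
Condition c) can be met because $\nabla u_n\to\nabla u$ at each point outside $\Sing(u)$. By a), the functions
$$
\tilde u_k(x)=\big(u_{n(k)}(x_k+r_kx)-u_{n(k)}(x_k)\big)/r_k
$$
form an approximating sequence on $\R^2$ with limit $u^\infty$. By b), their measures $\tilde\mu_k$ satisfy
$\tilde\mu_k\big((A_k-x_k)/r_k\big)\to0$. By c) and proposition \ref{basic} ii),
\begin{equation}\label{persist}
\osc(x_k)\to0\quad\text{if $u^\infty$ is differentiable at }0 .
\end{equation}

Suppose that a compact set contains infinitely many different points $x_k$ with $\osc(x_k)\geq\varepsilon$. Then
$\mu(\{x_k\})\to0$. So we can choose $r_k\to0$ such that the discs $A_k=\overline{B_{\sqrt{r_k}}(x_k)}$ satisfy
$\mu(A_k)\to0$. Now $\tilde\mu_k\to0$ on all compact sets, and proposition \ref{three} applies with any point $a$ as
origin. Hence $(x-a)\cdot\nabla u^\infty-u^\infty$ takes at most three values. Using $a=0$, $(1,0)$ and $(0,1)$, we see
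that $\nabla u^\infty$ takes finitely many values. On a disc around $0$, $u^\infty$ agrees with a homogeneous solution, so
its gradient is continuous on the punctured disc by proposition \ref{cones} i). It is therefore constant there. This
contradicts \eqref{persist} and proves i).

Now let $u^\infty$ be a blow-up at $x_0$ along the radii $r_k$. Take $x_k=x_0$ and
$$
A_k=\{x:\ r_k/k\leq|x-x_0|\leq\sqrt{r_k}\}.
$$
We have $\mu(A_k)\to0$, since the punctured discs around $x_0$ decrease to the empty set. By proposition \ref{three},
$\phi=x\cdot\nabla u^\infty-u^\infty$ takes finitely many values and vanishes near $0$. By i), applied to $u^\infty$, the
function $\phi$ is continuous on the complement of an at most countable set. This complement is connected, so $\phi=0$ and
$u^\infty$ is homogeneous. It is $C^1$ away from $0$ by proposition \ref{cones} i). If it is linear, then $\osc(x_0)=0$ by
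\eqref{persist}. The converse is the definition of differentiability.
\end{proof}

Together, the realization theorem and the structure theorem identify the singular sets with the at most countable sets. They
also locate the threshold for full regularity.

\begin{Theo}[Quartic criterion]
Let $G$ be a monotone field such that
$$
\limsup_{t\to0}\frac{m_L(t)}{t^4}=\infty .
$$
Then every solution with $|\nabla u|\leq L$ is of class $C^1$.
\end{Theo}

\begin{proof}
A blow-up at a singular point would be a nonlinear homogeneous solution with gradient bounded by $L$. Proposition
\ref{cones} ii) excludes this. So $\Sing(u)$ is empty, $\osc$ vanishes identically, and $\nabla u$ is continuous.
\end{proof}

\begin{Cor}
Let $\sigma$ be positive and nondecreasing on $(0,1]$, and consider the monotone fields such that
$$
(G(a)-G(b))\cdot(a-b)\geq\sigma(|a-b|)\qquad\text{for }0<|a-b|\leq1 .
$$
If $\limsup_{t\to0}\sigma(t)/t^4=\infty$, all their solutions are $C^1$. Otherwise, one of them has a Lipschitz solution on
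$\D$ which is nowhere $C^1$. For $\sigma(t)=t^s$, the first case occurs exactly when $s<4$.
\end{Cor}

\begin{proof}
The quantity $(G(a)-G(b))\cdot(a-b)$ decreases when $b$ moves towards $a$ along the segment $[a,b]$. Hence
$m_L(t)\geq\sigma(t)$ for small $t$, and the first assertion follows from the quartic criterion. In the other case,
$\sigma(t)\leq Ct^4$ on $(0,1]$ for some $C$. Multiply by $C$ the field which the realization theorem associates with a
countable dense set.
\end{proof}

\begin{Rem}
Unlike the criteria of \cite{DS}, \cite{LL} and \cite{LT}, the quartic criterion makes no assumption on the size or the shape
of the degeneracy set. We have not shown that the blow-up at a singular point is independent of the sequence of radii. It is
natural to ask whether this is so, and whether singular solutions can be dense in the disc when $G$ is smooth.
\end{Rem}

\begin{thebibliography}{AIM}

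\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal
mappings in the plane}, Princeton University Press, 2009.

\bibitem[B]{B} B. Banos, \emph{Monge-Amp\`ere equations and generalized complex geometry. The two-dimensional case},
J. Geom. Phys. 57 (2007).

\bibitem[Cr]{Cr} M. Crainic, \emph{Generalized complex structures and Lie brackets}, Bull. Braz. Math. Soc. 42 (2011).

\bibitem[DS]{DS} D. De Silva, O. Savin, \emph{Minimizers of convex functionals arising in random surfaces},
Duke Math. J. 151 (2010).

\bibitem[HN]{HN} P. Hartman, L. Nirenberg, \emph{On spherical image maps whose Jacobians do not change sign},
Amer. J. Math. 81 (1959).

\bibitem[K]{K} M. V. Korobkov, \emph{Properties of the $C^1$-smooth functions with nowhere dense gradient range},
Siberian Math. J. 48 (2007).

\bibitem[La]{La} T. Lacombe, \emph{Average gradient localisation for degenerate elliptic equations in the plane},
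arXiv:2601.03078.

\bibitem[LL]{LL} T. Lacombe, X. Lamy, \emph{On $C^1$ regularity for degenerate elliptic equations in the plane},
arXiv:2407.00775.

\bibitem[LT]{LT} X. Lamy, R. Tione, \emph{Hyperbolic regularization effects for degenerate elliptic equations},
arXiv:2601.04753.

\bibitem[LP]{LP} A. Lorent, G. Peng, \emph{Regularity of the eikonal equation with two vanishing entropies},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem[L]{L} V. V. Lychagin, \emph{Contact geometry and non-linear second-order differential equations},
Russian Math. Surveys 34 (1979).

\bibitem[M1]{M1} C. B. Morrey, \emph{On the solutions of quasi-linear elliptic partial differential equations},
Trans. Amer. Math. Soc. 43 (1938).

\bibitem[M2]{M2} C. B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.

\bibitem[MS]{MS} S. M\"uller, V. \v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to
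regularity}, Ann. of Math. 157 (2003).

\bibitem[Sc]{Sc} I. J. Schoenberg, \emph{Metric spaces and positive definite functions}, Trans. Amer. Math. Soc. 44 (1938).

\bibitem[S]{S} V. \v{S}ver\'ak, \emph{On Tartar's conjecture}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).

\bibitem[V]{V} F. A. Valentine, \emph{A Lipschitz condition preserving extension for a vector function},
Amer. J. Math. 67 (1945).

\end{thebibliography}

\end{document}
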